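\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}

\newcommand{\mR}{\mathbb{R}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hb}{\widehat{b}}
\newcommand{\hbeta}{\widehat{\beta}}
\newcommand{\hTheta}{\widehat{\Theta}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\renewcommand{\thelemma}{A\arabic{lemma}}

\begin{document}

\title{\bf Efficient Inference for Cox Models without Sparsity:\\ The Dimension Threshold Is $n/\log n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a Cox model with $n$ subjects and $p$ covariates, Xia, Nan and Li (2021) obtained asymptotically normal estimates of the regression coefficients without assuming a sparse inverse information matrix. Their theorem needs $p\log p=o(\sqrt n)$ even when only one coefficient is nonzero. We propose an estimator that averages solutions of the partial likelihood score equation over random complex case weights, which have mean one and vanishing higher moments. Under weaker regularity conditions, and with no sparsity of any kind, every linear combination of this estimator is asymptotically normal with the efficient variance whenever $p\le c_0n/\log n$. The order of this range is optimal. If $p\ge C_0n/\log n$, no estimator of a single coefficient is uniformly $\sqrt n$-consistent under the same conditions, and if $p\log n/n\to\infty$, no polynomial rate is attainable.
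\end{abstract}

\section{Introduction}

Inference in the proportional hazards model of Cox (1972) is usually based on the maximum partial likelihood estimator (MPLE). When the number of covariates $p$ is fixed, the MPLE is asymptotically normal (Andersen and Gill, 1982), and its variance attains the semiparametric efficiency bound (Begun et al., 1983). Survival studies with genetic data often adjust for hundreds of covariates, so it matters how fast $p$ may grow with the sample size $n$ before inference of this quality becomes impossible.

Much of the literature relies on sparsity. Fang et al.\ (2017), Kong et al.\ (2018), Yu et al.\ (2018) and Fan et al.\ (2026) correct the bias of the lasso under sparsity conditions on both the coefficient vector $\beta^0$ and the inverse information matrix $\Theta$. Xia et al.\ (2021) removed the sparsity condition on $\Theta$ in the setting $p<n$. They proved that a debiased lasso estimator of $c^T\beta^0$ is asymptotically normal, for unit vectors $c$ with bounded $\ell_1$ norm, provided that
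\begin{equation}\label{eq:old}
\|\Theta\|_{1,1}^2\,p\,s_0\log(p)/\sqrt n\to0 .
\end{equation}
Here $s_0$ is the number of nonzero coefficients and $\|\Theta\|_{1,1}$ is the largest absolute column sum of $\Theta$. Recent work building on their estimator quotes the same condition (Zhang and Li, 2026). It forces $p\log p=o(\sqrt n)$ if $s_0\ge1$, and $p=o(n^{1/4})$ if $\beta^0$ is dense. Bradic et al.\ (2011) obtained normality with $o(n^{1/3})$ active covariates. For Gaussian covariates, Ye et al.\ (2022) described the bias and variance of the MPLE when $p/n$ has a positive limit.

Larger dimensions have been reached in other models by higher-order bias correction. For estimating equations that are sums of independent, light-tailed terms, Lin et al.\ (2024) showed that the jackknife moves the barrier from about $n^{1/2}$ to about $n^{2/3}$. Corrections of arbitrary order for smooth functionals of means and covariances were developed by Zhou et al.\ (2021), Koltchinskii (2022) and Chang and Kuchibhotla (2026), among others. The higher-order influence functions of Robins et al.\ (2008) give asymptotically normal estimators of bilinear forms in an inverse Gram matrix in dimension up to order $n/\log^3n$ (Liu et al., 2017, 2026). To our knowledge, no result of this strength is available for the Cox model, whose coefficients solve a nonlinear equation involving the risk sets.

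We determine, up to a constant factor, the largest dimension that permits efficient inference under the regularity conditions of Xia et al.\ (2021). First, we construct a new estimator for which \eqref{eq:old} is replaced by $p\le c_0n/\log n$. The restrictions on $s_0$, $\|\Theta\|_{1,1}$ and $\|c\|_1$ all disappear, one regularity assumption is dropped, and the normal approximation holds with an explicit uniform error bound. Second, we prove that $\sqrt n$-consistent estimation is impossible when $p\ge C_0n/\log n$. In particular, $p=o(n)$ is not sufficient.

Our construction has two antecedents. Complex-valued simulation was used to remove the bias caused by Gaussian measurement error by Novick and Stefanski (2002), following Stefanski (1989). Removing the terms of an expansion in which one observation appears repeatedly is the principle behind $U$-statistics and higher-order influence functions. We use complex case weights to remove these terms at all orders at once, without computing the expansion or splitting the sample. The lower bound uses the moment matching method of Lepski et al.\ (1999) and Cai and Low (2011).

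Section~\ref{sec:method} defines the estimator, Section~\ref{sec:theory} states the results, and Section~\ref{sec:conclusion} discusses their scope. The Appendix states five lemmas and proves the theorems. The lemmas are proved in the Supplementary Materials that follow it.

\section{Method}\label{sec:method}

\subsection{Background and set-up}

For $u\in\mC^p$, we write $u^T$ for the transpose, $u^*$ for the conjugate transpose, and $u^{\otimes0}=1$, $u^{\otimes1}=u$, $u^{\otimes2}=uu^T$. The symbol $\|\cdot\|$ denotes the Euclidean norm of a vector, the spectral norm of a matrix, or the total variation norm of a measure. The positive semidefinite order is $\preceq$. For a measure $\nu$, we write $\nu f=\int f\,d\nu$, and $\nu^r$ is the $r$-fold product measure.

Given covariates $X\in\mR^p$, the failure time $T$ has hazard $h_0(t)\exp(X^T\beta^0)$ and is independent of the censoring time $T_c$. Let $H_0(t)=\int_0^th_0(s)\,ds$, $Y=\min(T,T_c)$ and $\delta=1(T\le T_c)$. We observe $n\ge3$ independent copies $Z_i=(Y_i,\delta_i,X_i)$ of $Z=(Y,\delta,X)$, whose law is $P$. Define
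\[
\mu_r(t)=\E\{1(Y\ge t)X^{\otimes r}e^{X^T\beta^0}\},\quad \eta_0=\mu_1/\mu_0,\quad
\Sigma=\E[\delta\{X-\eta_0(Y)\}^{\otimes2}],\quad \Theta=\Sigma^{-1}.
\]
Equivalently, $\Sigma=\int(\mu_2-\mu_1^{\otimes2}/\mu_0)\,dH_0$, the integral being taken over the follow-up period. The efficiency bound for $c^T\beta^0$ is $c^T\Theta c$.

\subsection{Debiasing with complex case weights}

Fix $R\ge4$, and put $q=4/R^2$ and $w_0=1/(1-q)$. Let $W=w_0$ with probability $1-q$. Otherwise let $W=Re^{\mathrm{i}\theta}$, where $\theta\in[0,2\pi)$ has density
\[
\frac1{2\pi}\Big\{1-\frac{2(1-q)}{q}\sum_{j\ge2}(w_0/R)^j\cos(j\theta)\Big\}.
\]
The subtracted term is at most $w_0/\{2(1-w_0/R)\}\le1$, so this is indeed a density. The circle contributes $0$ to $\E W$, and contributes $-(1-q)w_0^j$ to $\E W^j$ for $j\ge2$. Hence
\begin{equation}\label{eq:weights}
\E W=1,\qquad \E W^j=0\ \ (j\ge2),\qquad |W|\le R,\qquad \E|W-1|\le q(R+2)\le6/R.
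\end{equation}
It follows that every $f$ holomorphic on a neighborhood of $\{|w|\le R\}$ satisfies
\begin{equation}\label{eq:linear}
\E f(W)=f(0)+f'(0).
\end{equation}
Thus an observation with weight $W$ enters a holomorphic statistic linearly on average, which will remove the bias. The last bound in \eqref{eq:weights} will make the weighted score equation well posed.

For $w\in\mC^n$, define the weighted score and information by
\[
U_w(\beta)=\frac1n\sum_{i=1}^nw_i\delta_i\left\{X_i-\frac{\sum_jw_j1(Y_j\ge Y_i)e^{X_j^T\beta}X_j}{\sum_jw_j1(Y_j\ge Y_i)e^{X_j^T\beta}}\right\},\qquad J_w(\beta)=-\frac{\partial U_w(\beta)}{\partial\beta^T}.
\]
For a constant $D$, we look for a zero of $U_w$ in the convex set
\[
\cC=\{\beta\in\mC^p:\ |\re X_i^T\beta|\le D,\ |\im X_i^T\beta|\le1/10,\ i=1,\dots,n\}.
\]
If $U_w$ is well defined on $\cC$ and has exactly one zero there, at which $J_w$ is invertible, call that zero $\hbeta(w)$ and set $\hTheta(w)=J_w\{\hbeta(w)\}^{-1}$. Otherwise set $\hbeta(w)=0$ and $\hTheta(w)=I_p$.

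Draw $W^{(1)},\dots,W^{(B)}\in\mC^n$, with all entries independent copies of $W$, independently of the data. The proposed estimators of $\beta^0$ and $\Theta$ are
\begin{equation}\label{eq:est}
\hb=\frac1B\sum_{b=1}^B\re\hbeta(W^{(b)}),\qquad \hTheta=\frac1B\sum_{b=1}^B\re\hTheta(W^{(b)}).
\end{equation}
The matrix $\hTheta$ is symmetric, and it is positive definite on the high-probability event used in the proofs. Studentized statistics are set to zero when they are undefined.

\subsection{Tuning parameters and computation}

The theory requires $D$ and $R$ to be sufficiently large constants. The number of draws $B\le n$ may tend to infinity arbitrarily slowly. No initial estimator is needed: by Lemma~\ref{lem:expansion}, with high probability the iteration
\begin{equation}\label{eq:iter}
\beta\leftarrow\operatorname{Proj}_{\cC}\{\beta+hU_w(\beta)\}
\end{equation}
converges geometrically to $\hbeta(w)$ from any point of $\cC$, such as $0$, when the step size $h$ is a small constant. Each Euclidean projection is a quadratic program with $2p$ real variables and $4n$ linear constraints.

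\section{Theoretical results}\label{sec:theory}

Fix positive constants $K,K_1,\pi_0,\zeta_{\min},\zeta_{\max}$, which we call the model constants. Let $\mathcal P_p$ be the class of Cox models with $p$ covariates that satisfy the following conditions.
\begin{itemize}
\item[] \textit{Assumption 1.} $\|X\|\le K\sqrt p$ almost surely.
\item[] \textit{Assumption 2.} $|X^T\beta^0|\le K_1$ almost surely.
\item[] \textit{Assumption 3.} Follow-up ends at a finite time $\tau$, so that $Y\le\tau$, and $P(Y\ge\tau)\ge\pi_0$.
\item[] \textit{Assumption 4.} $\zeta_{\min}I_p\preceq\Sigma\preceq\zeta_{\max}I_p$.
\end{itemize}
Assumption 1 is implied by the condition $\|X\|_\infty\le K$ of Xia et al.\ (2021), and Assumptions 2--4 are their Assumptions 2, 3 and 5. We do not use their assumptions on the convergence of a predictable variation process. No further moment or tail condition is placed on the linear combinations of $X$.

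\begin{theorem}\label{thm:main}
Fix $D\ge K_1+1$. There is $R_0$, depending only on $D$ and the model constants, with the following property. For each $R\ge R_0$ there are $c_0,C>0$, depending only on $R$, $D$ and the model constants, such that if
\begin{equation}\label{eq:range}
p\le c_0n/\log n,\qquad 1\le B\le n,
\end{equation}
then for every $P\in\mathcal P_p$ and every nonzero $c\in\mR^p$,
\begin{equation}\label{eq:BE}
\sup_{t\in\mR}\left|\Pr\left\{\frac{\sqrt n\,c^T(\hb-\beta^0)}{(c^T\hTheta c)^{1/2}}\le t\right\}-\Phi(t)\right|\le Cr_n,\qquad r_n=\Big(\frac pn+\frac1B\Big)^{1/3},
\end{equation}
where $\Phi$ is the $N(0,1)$ distribution function. The same bound holds with $\Theta$ in place of $\hTheta$, and
\begin{equation}\label{eq:var}
\Pr\{|c^T\hTheta c/c^T\Theta c-1|>Cr_n\}\le Cr_n .
\end{equation}
\end{theorem}

Under \eqref{eq:range}, $r_n\to0$ as $n,B\to\infty$. Theorem~\ref{thm:main} therefore gives, for the estimator \eqref{eq:est}, the conclusion of Theorem 1 of Xia et al.\ (2021), with the efficient variance. The usual Wald procedures follow at once.

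\begin{corollary}
Under the conditions of Theorem~\ref{thm:main}, let $n,B\to\infty$, fix $\alpha\in(0,1)$, and put $z_{\alpha/2}=\Phi^{-1}(1-\alpha/2)$. The coverage probability of the interval $c^T\hb\pm z_{\alpha/2}(c^T\hTheta c/n)^{1/2}$ tends to $1-\alpha$, uniformly in $P\in\mathcal P_p$ and $c\ne0$. The corresponding test of $c^T\beta^0=t_0$ has asymptotic size $\alpha$, and its power tends to one if $\sqrt n|c^T\beta^0-t_0|/\|c\|\to\infty$.
\end{corollary}

Several linear combinations can be treated jointly, with no norm condition on the loading matrix.

\begin{theorem}\label{thm:joint}
Under the conditions of Theorem~\ref{thm:main}, let $n,B\to\infty$. For any sequence of matrices $A\in\mR^{l\times p}$ of rank $l$, with $l$ fixed,
\[
\sqrt n(A\Theta A^T)^{-1/2}A(\hb-\beta^0)\overset{\mathcal D}{\to}N(0,I_l),\qquad
n(\hb-\beta^0)^TA^T(A\hTheta A^T)^{-1}A(\hb-\beta^0)\overset{\mathcal D}{\to}\chi^2_l .
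\]
\end{theorem}

The next theorem shows that no method can improve the order of \eqref{eq:range}. Let $\mathcal P_p^\circ$ consist of the models with $\|X\|_\infty\le1$ that satisfy Assumptions 2--4 with $K_1=\log2$, $\pi_0=e^{-2}$, $\zeta_{\min}=1/4$ and $\zeta_{\max}=2$.

\begin{theorem}\label{thm:lower}
For every $\vartheta>0$ there are $C_0$ and $n_0$ such that, for all $n\ge n_0$ and $p\ge C_0n/\log n$,
\[
\inf_{\widetilde\beta_1}\ \sup_{P\in\mathcal P^\circ_p}\Pr\big(|\widetilde\beta_1-\beta^0_1|\ge n^{-\vartheta}\big)\ge\frac13 ,
\]
where the infimum is over all estimators, including randomized ones. This remains true if the baseline hazard, the censoring mechanism and the law of $X$ are known.
\end{theorem}

Taking $\vartheta<1/2$ rules out uniform $\sqrt n$-consistency. Since $\vartheta$ is arbitrary, the minimax error decays more slowly than every power of $n$ when $p\log n/n\to\infty$.

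\section{Concluding remarks}\label{sec:conclusion}

With bounded covariates, bounded relative risks and a well-conditioned information matrix, efficient inference on Cox regression coefficients is possible up to a dimension of order $n/\log n$, and $\sqrt n$-consistent inference is impossible beyond that order. We have not identified the best constants $c_0$ and $C_0$. Those given by the proofs are conservative, and we have not studied the finite-sample choice of $R$ or the numerical performance of the method.

Theorem~\ref{thm:lower} is a worst-case statement whose proof uses dense coefficients and a discrete design. It does not exclude larger dimensions for very sparse coefficients or for special covariate distributions, and we do not determine the thresholds for those smaller classes.

\section*{References}
\begingroup\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt\parsep=1pt}
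\item Andersen, P. K. and Gill, R. D. (1982). Cox's regression model for counting processes: A large sample study. \emph{Ann. Statist.}, 10:1100--1120.
\item Begun, J. M., Hall, W. J., Huang, W.-M., and Wellner, J. A. (1983). Information and asymptotic efficiency in parametric-nonparametric models. \emph{Ann. Statist.}, 11:432--452.
\item Bradic, J., Fan, J., and Jiang, J. (2011). Regularization for Cox's proportional hazards model with NP-dimensionality. \emph{Ann. Statist.}, 39:3092--3120.
\item Cai, T. T. and Low, M. G. (2011). Testing composite hypotheses, Hermite polynomials and optimal estimation of a nonsmooth functional. \emph{Ann. Statist.}, 39:1012--1041.
\item Chang, W. and Kuchibhotla, A. K. (2026). Sharp debiasing for smooth functional estimation in Banach spaces. arXiv:2604.01470.
\item Cox, D. R. (1972). Regression models and life-tables. \emph{J. R. Statist. Soc. B}, 34:187--202.
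\item Fan, Y., Gao, L., Li, D., and Lv, J. (2026). HSCI: Neyman-orthogonal causal inference under high-dimensional proportional hazards. arXiv:2606.14132.
\item Fang, E. X., Ning, Y., and Liu, H. (2017). Testing and confidence intervals for high dimensional proportional hazards models. \emph{J. R. Statist. Soc. B}, 79:1415--1437.
\item Freedman, D. A. (1975). On tail probabilities for martingales. \emph{Ann. Probab.}, 3:100--118.
\item Hoeffding, W. (1963). Probability inequalities for sums of bounded random variables. \emph{J. Amer. Statist. Assoc.}, 58:13--30.
\item Koltchinskii, V. (2022). Estimation of smooth functionals of covariance operators: Jackknife bias reduction and bounds in terms of effective rank. arXiv:2205.10280.
\item Kong, S., Yu, Z., Zhang, X., and Cheng, G. (2018). High dimensional robust inference for Cox regression models. arXiv:1811.00535.
\item Lepski, O., Nemirovski, A., and Spokoiny, V. (1999). On estimation of the $L_r$ norm of a regression function. \emph{Probab. Theory Related Fields}, 113:221--253.
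\item Lin, L., Su, F., Mou, W., Ding, P., and Wainwright, M. J. (2024). When is it worthwhile to jackknife? Breaking the quadratic barrier for $Z$-estimators. arXiv:2411.02909.
\item Liu, L., Mukherjee, R., Newey, W. K., and Robins, J. M. (2017). Semiparametric efficient empirical higher order influence function estimators. arXiv:1705.07577.
\item Liu, N., Li, C., Gu, Y., and Liu, L. (2026). Stabilized higher-order influence functions: Statistical theory of a class of bilinear forms. arXiv:2607.04743.
\item Novick, S. J. and Stefanski, L. A. (2002). Corrected score estimation via complex variable simulation extrapolation. \emph{J. Amer. Statist. Assoc.}, 97:472--481.
\item Robins, J., Li, L., Tchetgen, E., and van der Vaart, A. (2008). Higher order influence functions and minimax estimation of nonlinear functionals. \emph{IMS Collections}, 2:335--421.
\item Stefanski, L. A. (1989). Unbiased estimation of a nonlinear function of a normal mean with application to measurement error models. \emph{Comm. Statist. Theory Methods}, 18:4335--4358.
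\item Tropp, J. A. (2012). User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.}, 12:389--434.
\item Xia, L., Nan, B., and Li, Y. (2021). Statistical inference for Cox proportional hazards models with a diverging number of covariates. arXiv:2106.03244. Published in \emph{Scand. J. Statist.} (2023), doi:10.1111/sjos.12595.
\item Ye, H., Zhang, X., and Zhou, H. (2022). A modern theory for high-dimensional Cox regression models. arXiv:2204.01161.
\item Yu, Y., Bradic, J., and Samworth, R. J. (2018). Confidence intervals for high-dimensional Cox models. arXiv:1803.01150.
\item Zhang, Z. and Li, Y. (2026). Substantive-model-compatible multiple imputation for Cox regression with a diverging number of covariates. arXiv:2605.21757.
\item Zhou, F., Li, P., and Zhang, C.-H. (2021). High-order statistical functional expansion and its application to some nonsmooth problems. arXiv:2112.15591.
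\end{list}
\endgroup

\section*{Appendix}
\renewcommand{\theequation}{A\arabic{equation}}
\setcounter{equation}{0}

To prove Theorem~\ref{thm:main}, we pass from $P$ to the weighted empirical measure one observation at a time, in the manner of Lindeberg, and follow the zero of the score. By \eqref{eq:linear}, this zero is a martingale up to a negligible drift. A martingale inequality keeps all linear predictors close to their true values, and this in turn keeps the information matrix invertible along the path.

From now on, $C$ denotes a positive constant that may change from line to line. Except in the proof of Theorem~\ref{thm:lower}, it depends only on $D$, $R$ and the model constants. The constant $c_0$ is chosen last. Under \eqref{eq:range}, a small $c_0$ makes $p/n$ small and $n$ large.

\medskip\noindent\textbf{The score as a functional.}
Write $z=(y,\delta,x)$ and $z_j=(y_j,\delta_j,x_j)$ for integration variables, and $\iota_z$ for the unit mass at $z$. All measures below live on $[0,\tau]\times\{0,1\}\times\cX$, where $\cX$ is the support of $X$. Put $\|\beta\|_\cX=\sup_{x\in\cX}|x^T\beta|$, so that $\|\beta\|_\cX\le K\sqrt p\|\beta\|$. For a complex measure $\nu$ and $\beta\in\mC^p$, let
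\[
S_{\nu,\beta}(t)=\int1(y\ge t)e^{x^T\beta}d\nu(z),\qquad a_{\nu,\beta}(x,t)=e^{x^T\beta}/S_{\nu,\beta}(t),
\]
\[
U(\nu,\beta)=\int\delta_01(y_1\ge y_0)\,a_{\nu,\beta}(x_1,y_0)(x_0-x_1)\,d\nu^2(z_0,z_1).
\]
Then $U_w=U(n^{-1}\sum_iw_i\iota_{Z_i},\cdot)$. Let $\chi=\chi(z_0,z_1,z_2)=\delta_01(y_1\ge y_0,\,y_2\ge y_0)$. For a bounded function $a(x,t)$ and a positive measure $\Gamma$, define
\begin{align*}
G(\Gamma)&=\int\chi\,(x_1-x_2)^{\otimes2}\,d\Gamma^3,\\
J[\nu,a]&=\frac12\int\chi\,a(x_1,y_0)a(x_2,y_0)(x_1-x_2)^{\otimes2}\,d\nu^3,\\
\psi[\nu,a](z)&=\delta\int1(y_2\ge y)a(x_2,y)(x-x_2)\,d\nu(z_2)\\
&\quad-\int\chi(z_0,z,z_2)a(x,y_0)a(x_2,y_0)(x-x_2)\,d\nu^2(z_0,z_2).
\end{align*}
We write $J_{\nu,\beta}$ and $\psi_{\nu,\beta}$ when $a=a_{\nu,\beta}$. Note that $J[\nu,a]^T=J[\nu,a]$. Whenever $S_{\nu,\beta}$ is bounded away from zero, differentiation gives
\begin{equation}\label{eq:deriv}
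\frac{\partial U(\nu,\beta)}{\partial\beta^T}=-J_{\nu,\beta},\qquad \frac{d}{ds}U(\nu+s\omega,\beta)\Big|_{s=0}=\omega\psi_{\nu,\beta}.
\end{equation}

Let $a_0=a_{P,\beta^0}$ and $\psi_0=\psi_{P,\beta^0}$. Under the Cox model, $P(\delta=1,Y\in dt)=\mu_0(t)\,dH_0(t)$, and for bounded $F$,
\begin{equation}\label{eq:comp}
\E\{\delta F(X,Y)\}=\int\delta_01(y_1\ge y_0)a_0(x_1,y_0)F(x_1,y_0)\,dP^2(z_0,z_1).
\end{equation}
Thus $U(P,\beta^0)=0$ and $J_{P,\beta^0}=\Sigma$. Also $\psi_0(Z)=\int_0^\tau\{X-\eta_0(t)\}\,dM(t)$, where $M$ is the usual counting process martingale, so $P\psi_0=0$ and $P\psi_0^{\otimes2}=\Sigma$. Since $e^{-2K_1}\le a_0\le e^{2K_1}/\pi_0$, Assumption 4 yields constants $\gamma,L_0>0$, depending only on the model constants, such that
\begin{equation}\label{eq:GP}
G(P)\succeq16\gamma I_p,\qquad 27\|G(P)\|+2\le L_0 .
\end{equation}

Lemma~\ref{lem:monotone} shows that the information stays positive under small complex perturbations.

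\begin{lemma}\label{lem:monotone}
There are $\epsilon,\kappa\in(0,1)$, depending only on $D,\pi_0,\gamma$, with the following property. Let $\rho$ be a probability measure, $\sigma$ a positive measure and $\nu$ a complex measure such that
\[
\rho(y\ge\tau)\ge\pi_0/4,\quad G(\rho)\succeq\gamma I_p,\quad |\nu-\rho|\le\sigma,\quad \|\sigma\|\le2\epsilon,\quad \|G(\rho+\sigma)-G(\rho)\|\le2\epsilon .
\]
If $|\re x^T\beta|\le D$ and $|\im x^T\beta|\le1/10$ hold $(\rho+\sigma)$-almost everywhere, then $|S_{\nu,\beta}|\ge\kappa$ on $[0,\tau]$ and $\re(u^*J_{\nu,\beta}u)\ge\kappa\|u\|^2$ for all $u\in\mC^p$. Consequently $\|J_{\nu,\beta}^{-1}\|\le1/\kappa$, and any two such vectors $\beta,\beta'$ satisfy
\begin{equation}\label{eq:monotone}
\re\big[(\beta'-\beta)^*\{U(\nu,\beta)-U(\nu,\beta')\}\big]\ge\kappa\|\beta'-\beta\|^2 .
\end{equation}
\end{lemma}

Consider one weight vector $\mathbf W=(W_1,\dots,W_n)$. Let $\cF_k$ be the $\sigma$-field generated by $(Z_i,W_i)$, $i\le k$, and let $\E_k$ denote expectation given $\cF_k$. For $0\le k\le n$, put
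\begin{align*}
\nu_k&=\frac1n\sum_{i\le k}W_i\iota_{Z_i}+\frac{n-k}nP,&\rho_k&=\frac1n\sum_{i\le k}\iota_{Z_i}+\frac{n-k}nP,\\
\sigma_k&=\frac1n\sum_{i\le k}|W_i-1|\iota_{Z_i},&\Gamma_k&=\rho_k+\sigma_k+P.
\end{align*}
Let $\cE_k\in\cF_k$ be the event that
\[
\rho_k(y\ge\tau)\ge\frac{\pi_0}4,\quad G(\rho_k)\succeq\gamma I_p,\quad \|\sigma_k\|\le\epsilon,\quad \|G(\rho_k+\sigma_k)-G(\rho_k)\|\le\epsilon,\quad \|G(\Gamma_k)\|\le L_0 .
\]

\begin{lemma}\label{lem:event}
There is $R_0$, depending only on $D$ and the model constants, such that $\Pr(\bigcap_{k=0}^n\cE_k)\ge1-n^{-2}$ if $R\ge R_0$ and \eqref{eq:range} holds with $c_0$ small enough.
\end{lemma}

Lemma~\ref{lem:bounds} controls the changes in $J$ and $\psi$ using second moments only.

\begin{lemma}\label{lem:bounds}
Suppose that $|\nu|\le\Gamma$ and $P\le\Gamma$, and that $\|\Gamma\|$, $\|G(\Gamma)\|$, $\|\nu'\|$, $\sup|a|$ and $\sup|a'|$ are at most $C$. Let $u\in\mC^p$.

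(i) If $|a(x,t)-a'(x,t)|\le g(x)$ for all $x$ and $t$, then
\[
\|(J[\nu,a]-J[\nu,a'])u\|^2+P\big|u^T(\psi[\nu,a]-\psi[\nu,a'])\big|^2\le C\int\chi\,|u^T(x_1-x_2)|^2g(x_1)^2\,d\Gamma^3 .
\]

(ii) We have $\|J[\nu,a]\|\le C$, $P|u^T\psi[\nu,a]|^2\le C\|u\|^2$ and $\sup_z\|\psi[\nu,a](z)\|\le C\sqrt p$.

(iii) There is a function $\Psi_u\ge0$, determined by $\Gamma$ and $u$, such that $P\Psi_u^2\le C\|u\|^2$ and
\[
\big|u^T(\psi[\nu',a']-\psi[\nu,a])(z)\big|\le C\sup|a'-a|\,\Psi_u(z)+C\sqrt p\,\|\nu'-\nu\|\,\|u\| .
\]
\end{lemma}

In the last two lemmas, $R\ge R_0$ and \eqref{eq:range} holds with $c_0$ small enough. Lemma~\ref{lem:step} describes the effect of one observation. Its bound on $\E_kd$ is where \eqref{eq:linear} is used.

\begin{lemma}\label{lem:step}
Let $k<n$, and let $\beta_k$ be $\cF_k$-measurable. Suppose that $\cE_k$ holds, $U(\nu_k,\beta_k)=0$ and $\|\beta_k-\beta^0\|_\cX\le1/20$. Write $a_k,J_k,\psi_k$ for the values of $a,J,\psi$ at $(\nu_k,\beta_k)$. Then there is an $\cF_{k+1}$-measurable $d$ such that $U(\nu_{k+1},\beta_k+d)=0$ and, for all $u\in\mC^p$,
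\begin{gather}
\|d\|\le C\sqrt p/n,\qquad \|\E_kd\|\le C\sqrt p/n^2,\qquad \E_k|u^Td|^2\le C\|u\|^2/n^2,\label{eq:step1}\\
\E_k\big|u^T\{nJ_kd-W_{k+1}\psi_k(Z_{k+1})+P\psi_k\}\big|^2\le C(p/n)^2\|u\|^2 .\label{eq:step2}
\end{gather}
\end{lemma}

Lemma~\ref{lem:expansion} sums these increments. Its restriction on $\cX$ is removed in the proof of Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:expansion}
Suppose that $\cX$ has at most $n^6$ points. There are a random vector $\Delta\in\mC^p$ and an event $\cE$ with $\Pr(\cE)\ge1-2n^{-2}$ for which the following hold. On $\cE$, the score $U_{\mathbf W}$ has the unique zero $\hbeta(\mathbf W)=\beta^0+\Delta$ in $\cC$, the matrix $\re\hTheta(\mathbf W)$ is positive definite, and \eqref{eq:iter} is a contraction for a small constant $h>0$. For every unit vector $c\in\mR^p$,
\begin{gather}
\E\Big|\sqrt n\,c^T\Delta-\frac1{\sqrt n}\sum_{i=1}^nW_i\,c^T\Theta\psi_0(Z_i)\Big|^2\le Cp/n,\label{eq:exp1}\\
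\E\big[1_\cE\,|c^T\{\hTheta(\mathbf W)-\Theta\}c|^2\big]\le Cp/n.\label{eq:exp2}
\end{gather}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may take $\|c\|=1$. Suppose first that $|\cX|\le n^6$. The variables $\phi_i=c^T\Theta\psi_0(Z_i)$ are independent and centered, have variance $c^T\Theta c\in[1/\zeta_{\max},1/\zeta_{\min}]$, and satisfy $|\phi_i|\le C\sqrt p$. Apply Lemma~\ref{lem:expansion} to each of the $B$ weight vectors, and let $\overline W_i=B^{-1}\sum_bW_i^{(b)}$. Outside an event of probability at most $2B/n^2\le2/n$,
\[
\sqrt n\,c^T(\hb-\beta^0)=\frac1{\sqrt n}\sum_i\phi_i+\frac1{\sqrt n}\sum_i(\re\overline W_i-1)\phi_i+\xi,
\]
where $\E\xi^2\le Cp/n$ by \eqref{eq:exp1} and Minkowski's inequality. The second term has second moment at most $C/B$. Hence the sum of the last two terms exceeds $r_n$ in absolute value with probability at most $Cr_n$. Since $\E|\phi_i|^3\le C\sqrt p$, the Berry--Esseen theorem shows that the standardized first term is within $C\sqrt{p/n}$ of $N(0,1)$ in Kolmogorov distance. This proves \eqref{eq:BE} with $\Theta$ in place of $\hTheta$. In the same way, \eqref{eq:exp2} gives \eqref{eq:var}. The studentized bound follows because $\sup_t|\Phi\{t(1+s)\}-\Phi(t)|\le C|s|$ for $|s|\le1/2$.

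For general $P$, let $N=n^6$ and draw independent copies $X'_1,\dots,X'_N$ of $X$. Let
\[
P'=N^{-1}\sum_{j=1}^NP(\,\cdot\mid X=X'_j).
\]
Almost surely, $P'$ is a Cox model with the same $\beta^0$ and $h_0$, it satisfies Assumptions 1 and 2, and it has at most $N$ covariate values. A sample of size $n$ from $P'$ is generated by first drawing $n$ indices uniformly from $\{1,\dots,N\}$. Given that these indices are distinct, the sample has law $P^n$ after averaging over the $X_j'$. Therefore the probabilities of any event under $P^n$ and under the mixture $\E\{(P')^n\}$ differ by at most $n^2/N$.

Mark the quantities belonging to $P'$ with a prime. By Chebyshev's inequality, $P'(Y\ge\tau)\ge\pi_0/2$ with probability at least $1-C/N$. On that event,
\[
\|\Sigma'-\Sigma\|\le C\int_0^\tau\big(\|\mu'_2-\mu_2\|+\sqrt p\,\|\mu'_1-\mu_1\|+p\,|\mu'_0-\mu_0|\big)\,dH_0 .
\]
Each $\mu'_r(t)$ is an average of $N$ independent terms with mean $\mu_r(t)$ and Frobenius norm at most $Cp^{r/2}$. Also $H_0(\tau)\le e^{K_1}/\pi_0$, since $\int_0^\tau\mu_0\,dH_0\le1$. The right side therefore has expectation at most $Cp/\sqrt N\le Cn^{-2}$. So with probability at least $1-C/n$, we have $\|\Sigma'-\Sigma\|\le1/n$ and $P'$ satisfies Assumptions 1--4 with constants $K,K_1,\pi_0/2,\zeta_{\min}/2,2\zeta_{\max}$. In that case $|c^T\Theta'c/c^T\Theta c-1|\le C/n$. Choose $R_0$ and $c_0$ for these constants, apply the first part conditionally on $P'$, and average over $P'$.
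\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:joint}]
Let $\widetilde A=(A\Theta A^T)^{-1/2}A$. For fixed nonzero $u\in\mR^l$, the vector $c=\widetilde A^Tu$ satisfies $c^T\Theta c=\|u\|^2$. Theorem~\ref{thm:main} and the Cram\'er--Wold device give the first limit. By \eqref{eq:var} and polarization, $\widetilde A\hTheta\widetilde A^T\to I_l$ in probability, which gives the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We may assume $\vartheta<1/4$. Set
\[
\varrho=2e^{40/\vartheta},\qquad A_0=\varrho e^{\varrho+1},\qquad C_0=2A_0,\qquad L=\lfloor\vartheta\log(n)/10\rfloor .
\]
Let $m$ be the power of two in $[A_0n/\log n,\,2A_0n/\log n)$. For large $n$, we have $m\le\min(p,n)$, $L\ge1$ and $(2/\varrho)^L\le n^{-3}$.

\emph{The models.} Let $g_1,\dots,g_m\in\{-1,1\}^m$ be the rows of a Hadamard matrix whose first column consists of ones. The first $m$ coordinates of $X$ are $\xi g_I$, where the cell $I$ is uniform on $\{1,\dots,m\}$ and $\xi$ is an independent random sign. The remaining coordinates are further independent signs. Then $\E X=0$ and $\E X^{\otimes2}=I_p$. Take $h_0=1$ and $T_c=\tau=1$. For $\lambda_1,\dots,\lambda_m\in[1,2]$, let $\beta^0$ be $m^{-1}\sum_jg_j\log\lambda_j$, padded with zeros. Then
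\[
e^{X^T\beta^0}=\lambda_I^\xi\in[1/2,2],\qquad \beta_1^0=\frac1m\sum_{j=1}^m\log\lambda_j .
\]
We have $P(Y\ge1)\ge e^{-2}$, and for $u\in\mR^p$,
\[
u^T\Sigma u=\int_0^1\min_{s\in\mR}\E\big\{\lambda_I^\xi\exp(-t\lambda_I^\xi)(u^TX-s)^2\big\}\,dt .
\]
The factor $\lambda_I^\xi\exp(-t\lambda_I^\xi)$ lies in $[1/4,2]$, so all these models belong to $\mathcal P_p^\circ$.

\emph{Two priors.} Put $M=2L+1$, $t_i=1+i/M$ and $\omega_i=(-1)^{M-i}\binom Mit_i^L$ for $0\le i\le M$. An $M$th difference annihilates polynomials of degree less than $M$, so $\sum_i\omega_it_i^j=0$ for all integers $|j|\le L$. The $M$th derivative of $t^L\log t$ is $(-1)^L(L!)^2t^{-L-1}$. By the mean value theorem for differences,
\[
\Big|\sum_i\omega_i\log t_i\Big|\ge M^{-M}(L!)^22^{-L-1},\qquad\text{while}\qquad\sum_i|\omega_i|\le2^{3L+1}.
\]
The positive and negative parts of the signed measure with masses $\omega_i$ at $t_i$ have equal total mass. Normalize them to probability measures $\Pi_+$ and $\Pi_-$ on $[1,2]$. They give the same integral to $\lambda^j$ for $|j|\le L$. Since $M\le3L$ and $L!\ge(L/e)^L$, for large $n$,
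\begin{equation}\label{eq:gap}
\Big|\int\log\lambda\,d(\Pi_+-\Pi_-)\Big|\ge\frac{(12e)^{-2L}}{6L}\ge e^{-9L}\ge4n^{-\vartheta}.
\end{equation}
Let $Q_\pm$ be the law of the sample when $\lambda_1,\dots,\lambda_m$ are drawn independently from $\Pi_\pm$.

\emph{The mixtures are close.} The covariates have the same law under $Q_+$ and $Q_-$, and they determine the cells and the signs $\xi_i$. Given the covariates, outcomes in different cells are independent under both mixtures. In a cell with $k$ subjects, the likelihood ratio of the parameter $\lambda$ against the parameter $1$ is
\[
F(\lambda)=\prod_{i\text{ in the cell}}\lambda^{\xi_i\delta_i}\exp\{(1-\lambda^{\xi_i})Y_i\}.
\]
This function is holomorphic on $\mC\setminus\{0\}$, and $|F|\le A_0^k$ on $\{1/\varrho\le|\lambda|\le\varrho\}$. Its $j$th Laurent coefficient is therefore at most $A_0^k\varrho^{-|j|}$ in modulus. On $[1,2]$, the terms with $|j|>L$ sum to at most $2A_0^k(2/\varrho)^L$ in modulus, and the other terms have equal integrals under $\Pi_+$ and $\Pi_-$. So the total variation distance between the two mixtures in this cell is at most $2A_0^kn^{-3}$. The cell size $k$ is binomial with parameters $n$ and $1/m$, whence $\E A_0^k\le e^{A_0n/m}\le n$. Summing over the cells shows that the total variation distance between $Q_+$ and $Q_-$ is at most $2m/n^2\le2/n$.

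\emph{Conclusion.} Under either prior, Chebyshev's inequality shows that $\beta_1^0$ is within $n^{-\vartheta}$ of $\int\log\lambda\,d\Pi_\pm$ with probability at least $1-n^{2\vartheta}/m=1-o(1)$. Suppose that an estimator had error less than $n^{-\vartheta}$ with probability at least $2/3$ in every model above. By \eqref{eq:gap}, choosing the nearer of the two prior means would give a test of $Q_+$ against $Q_-$ whose two error probabilities sum to at most $2/3+o(1)$. That sum must be at least $1-2/n$, which is a contradiction for large $n$.
\end{proof}

\section*{Supplementary Materials: Proofs of the lemmas}
\renewcommand{\theequation}{S\arabic{equation}}
\setcounter{equation}{0}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:monotone}}]
For $t\in[0,\tau]$, the number $S_{\rho,\beta}(t)$ has argument in $[-1/10,1/10]$ and modulus in $[e^{-D}\pi_0/5,\,e^D]$. Also $|S_{\nu,\beta}-S_{\rho,\beta}|\le2\epsilon e^D$. For small $\epsilon$, therefore, $S_{\nu,\beta}(t)$ has argument in $[-1/5,1/5]$ and modulus in $[e^{-D}\pi_0/10,\,2e^D]$. The product $a_{\nu,\beta}(x_1,t)a_{\nu,\beta}(x_2,t)$ then has argument in $[-3/5,3/5]$, real part at least $e^{-4D}/5$, and modulus at most $100e^{4D}/\pi_0^2$.

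We have $u^*(x_1-x_2)^{\otimes2}u=|u^T(x_1-x_2)|^2$ and $|\nu^3-\rho^3|\le(\rho+\sigma)^3-\rho^3$. Hence
\[
\re(u^*J_{\nu,\beta}u)\ge\frac{e^{-4D}}{10}\,u^*G(\rho)u-\frac{50e^{4D}}{\pi_0^2}\,u^*\{G(\rho+\sigma)-G(\rho)\}u\ge\frac{e^{-4D}\gamma}{20}\|u\|^2
\]
for small $\epsilon$. Integrating \eqref{eq:deriv} along the segment from $\beta$ to $\beta'$ gives \eqref{eq:monotone}.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:event}}]
We first record a concentration bound. Let $V$ be a $V$-statistic of order three in $n$ independent and identically distributed variables. Suppose that its kernel $H$ is a positive semidefinite $p\times p$ matrix with $\|H\|\le Cp$ and $\|\E H\|\le C$, where the expectation uses three independent arguments. Then $\|\E H^2\|\le Cp$, and $V$ differs from the associated $U$-statistic $V'$ by at most $Cp/n$ in norm.

The statistic $V'$ is an average, over permutations, of means of $\lfloor n/3\rfloor$ independent copies of $H$ (Hoeffding, 1963). For independent centered symmetric matrices $A_i$ with $\|A_i\|\le b$, the matrix Bernstein bound (Tropp, 2012, Sections 3 and 6) gives
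\[
\E\operatorname{tr}\exp\Big(\theta\sum_iA_i\Big)\le p\exp\Big(\theta^2\Big\|\sum_i\E A_i^2\Big\|\Big),\qquad|\theta|\le1/b .
\]
By convexity of the trace exponential, $\E\operatorname{tr}\exp\{\theta(V'-\E H)\}\le p\exp(C\theta^2p/n)$ for $|\theta|\le n/(Cp)$. Markov's inequality yields
\begin{equation}\label{eq:conc}
\Pr(\|V-\E H\|>t)\le2p\exp\{-nt^2/(Cp)\},\qquad Cp/n\le t\le1 .
\end{equation}

Let $P_k$ be the empirical measure of $Z_1,\dots,Z_k$, and put $\bar\rho=P_n+2P$ and $m=\lceil n/2\rceil$. For every $k$, we have $\rho_k+P\le\bar\rho$ and $\sigma_k\le\sigma_n$, and either $\rho_k\ge P/2$ or $\rho_k\ge P_m/2$. Expanding the product measures shows that
\[
0\preceq G(\rho_k+\sigma_k)-G(\rho_k)\preceq G(\bar\rho+\sigma_n)-G(\bar\rho),\qquad G(\Gamma_k)\preceq G(\bar\rho+\sigma_n).
\]
In view of \eqref{eq:GP}, all the events $\cE_k$ hold if
\begin{gather*}
P_m(y\ge\tau)\ge\pi_0/2,\qquad\|\sigma_n\|\le\epsilon,\\
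G(P_m)\succeq8\gamma I_p,\qquad\|G(\bar\rho)\|\le L_0-1,\qquad\|G(\bar\rho+\sigma_n)-G(\bar\rho)\|\le\epsilon .
\end{gather*}
The three matrices in the second line are $V$-statistics of the type above. For example, $\bar\rho+\sigma_n$ is the average of the independent measures $2P+(1+|W_i-1|)\iota_{Z_i}$. The three kernels have means $G(P)$, $27G(P)$ and $\{(3+\E|W-1|)^3-27\}G(P)$.

By \eqref{eq:weights}, we can choose $R_0$ so that, for $R\ge R_0$, both $\E|W-1|$ and the norm of the last mean are at most $\epsilon/2$. Hoeffding's inequality and \eqref{eq:conc} then bound the total failure probability by $Cp\exp\{-n/(Cp)\}$. This is at most $n^{-2}$ for small $c_0$.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:bounds}}]
Put $f(x,x')=|u^T(x-x')|^2\{g(x)^2+g(x')^2\}$. For $u'\in\mC^p$, the Cauchy--Schwarz inequality gives
\[
\big|u'^T(J[\nu,a]-J[\nu,a'])u\big|^2\le C\,u'^*G(\Gamma)u'\int\chi f(x_1,x_2)\,d\Gamma^3 .
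\]
It also gives $|u^T(\psi[\nu,a]-\psi[\nu,a'])(z)|^2\le C\Lambda_f(z)$, where
\[
\Lambda_f(z)=\delta\int1(y_2\ge y)f(x,x_2)\,d\Gamma(z_2)+\int\chi(z_0,z,z_2)f(x,x_2)\,d\Gamma^2(z_0,z_2).
\]
Integrate against $P$, using \eqref{eq:comp} for the first term. Since $a_0\le C$ and $P\le\Gamma$, we obtain $P\Lambda_f\le C\int\chi f(x_1,x_2)\,d\Gamma^3$. Symmetry in $z_1$ and $z_2$ proves (i).

The first two bounds in (ii) are the case $a'=0$ of (i), and the third follows from Assumption 1.

For (iii), take $\Psi_u^2=\Lambda_{f_0}$ with $f_0(x,x')=|u^T(x-x')|^2$. The pointwise bound above controls $\psi[\nu,a']-\psi[\nu,a]$. The remaining difference $\psi[\nu',a']-\psi[\nu,a']$ has norm at most $C\sqrt p\|\nu'-\nu\|$, because the integrands defining $\psi$ have norm at most $C\sqrt p$.
\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:step}}]
We work conditionally on $\cF_k$, and write $(Z,W)=(Z_{k+1},W_{k+1})$.

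\emph{A holomorphic zero.} Fix $z$, and let $s_*=c_1/\sqrt p$ for a small constant $c_1\in(0,1)$. For complex $w$ and $s$ with $|w|<2R$ and $|s|<s_*$, put
\[
\nu(w,s)=\nu_k+(w/n)\iota_z+sP .
\]
Then $|\nu(w,s)-\rho_k|\le\sigma$, where $\sigma=\sigma_k+s_*P+(2R/n)\iota_z$. On $\cE_k$,
\[
\|\sigma\|\le\epsilon+s_*+2R/n,\qquad\|G(\rho_k+\sigma)-G(\rho_k)\|\le\epsilon+7s_*L_0+Cp/n .
\]
Both bounds are at most $2\epsilon$ when $c_1$ and $c_0$ are small. Let $\mathcal B$ be the closed ball in $\mC^p$ with center $\beta_k$ and radius $r_*=1/(20K\sqrt p)$. Every $\beta\in\mathcal B$ has $\|\beta-\beta^0\|_\cX\le1/10$. So Lemma~\ref{lem:monotone} applies to $\nu(w,s)$ throughout $\mathcal B$, and Lemma~\ref{lem:bounds} applies with $\Gamma=\Gamma_k+(2R/n)\iota_z$.

Integrate \eqref{eq:deriv} along the segment from $\nu_k$ to $\nu(w,s)$. Lemma~\ref{lem:bounds}(ii) gives $\|\psi(z)\|\le C\sqrt p$ and $\|P\psi\|\le C$ on this segment, so
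\[
\|U\{\nu(w,s),\beta_k\}\|\le C(|w|\sqrt p/n+|s|)<\kappa r_*
\]
for small $c_1$ and $c_0$. By \eqref{eq:monotone}, $\re[(\beta-\beta_k)^*U\{\nu(w,s),\beta\}]<0$ on the boundary of $\mathcal B$. Brouwer's theorem therefore provides a zero $f_z(w,s)$ of $U\{\nu(w,s),\cdot\}$ in the interior of $\mathcal B$. By \eqref{eq:monotone} again, it is the only zero in $\mathcal B$, and
\begin{equation}\label{eq:move}
\|f_z(w,s)-\beta_k\|\le C(|w|\sqrt p/n+|s|).
\end{equation}
Uniqueness makes this zero a measurable function of all its arguments. Together with the implicit function theorem, it also makes $f_z$ holomorphic in $(w,s)$. Set $d=f_Z(W,-1/n)-\beta_k$. Then $U(\nu_{k+1},\beta_k+d)=0$ and $\|d\|\le C\sqrt p/n$.

\emph{The drift.} The function $f(s)=f_z(0,s)$ does not depend on $z$. By \eqref{eq:deriv},
\[
\partial_wf_z(0,s)=n^{-1}J^{-1}\psi(z),\qquad f'(s)=J^{-1}P\psi,
\]
where $J$ and $\psi$ are evaluated at $(\nu_k+sP,f(s))$. Averaging first over $W$ by \eqref{eq:linear}, and then over $Z$, we get
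\[
\E_kd=f(-1/n)+n^{-1}f'(-1/n)-f(0).
\]
Cauchy's estimate and \eqref{eq:move} give $\|f''(s)\|\le C/s_*\le C\sqrt p$ for $|s|\le s_*/2$. Since $1/n\le s_*/2$, Taylor's formula at $-1/n$ yields $\|\E_kd\|\le C\sqrt p/n^2$.

\emph{Second moments.} Let $\omega=(W\iota_Z-P)/n$. Applying \eqref{eq:deriv} to the identity $U(\nu_k+\omega,\beta_k+d)=U(\nu_k,\beta_k)$ gives
\begin{equation}\label{eq:incr}
J_kd=\omega\psi_k+e_1-e_2,
\end{equation}
where
\[
e_1=\int_0^1\omega(\psi_{\nu_k+\theta\omega,\,\beta_k+d}-\psi_k)\,d\theta,\qquad e_2=\Big\{\int_0^1(J_{\nu_k,\,\beta_k+\theta d}-J_k)\,d\theta\Big\}d .
\]
The denominators $S$ have modulus at least $\kappa$. Hence, for $\nu'=\nu_k+\theta\omega$ with $\theta\in[0,1]$ and for $\beta'\in\mathcal B$,
\begin{equation}\label{eq:lip}
|a_{\nu',\beta'}(x,t)-a_k(x,t)|\le C\Big\{|x^T(\beta'-\beta_k)|+\int|x_3^T(\beta'-\beta_k)|\,d\Gamma_k(z_3)+\|\nu'-\nu_k\|\Big\}.
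\end{equation}
For the coefficients occurring in $e_1$, the right side is at most $Cp/n$. Lemma~\ref{lem:bounds}(iii) with $\Gamma=\Gamma_k$ gives $|u^Te_1|\le Cpn^{-2}\{\Psi_u(Z)+\|u\|\}$, and so
\begin{equation}\label{eq:e1}
\E_k|u^Te_1|^2\le Cp^2n^{-4}\|u\|^2 .
\end{equation}

To bound $e_2$, let $\mathcal M=\sup_{\|u\|=1}\E_k|u^Td|^2$, which is finite, and let $g(x)=|x^Td|+\int|x_3^Td|\,d\Gamma_k(z_3)$. For each $x\in\cX$, we have $\E_kg(x)^2\le Cp\mathcal M$. The measure $\Gamma_k$ is $\cF_k$-measurable and $\|d\|^2\le Cp/n^2$. So the symmetry of $J$, \eqref{eq:lip} and Lemma~\ref{lem:bounds}(i) give
\begin{equation}\label{eq:e2}
\E_k|u^Te_2|^2\le\frac{Cp}{n^2}\int\chi\,|u^T(x_1-x_2)|^2\,\E_kg(x_1)^2\,d\Gamma_k^3\le C(p/n)^2\mathcal M\|u\|^2 .
\end{equation}
Finally, $\E_k|u^T\omega\psi_k|^2\le C\|u\|^2/n^2$ by Lemma~\ref{lem:bounds}(ii). Apply these three bounds to \eqref{eq:incr} with $J_k^{-1}u$ in place of $u$. This gives $\mathcal M\le Cn^{-2}+C(p/n)^2\mathcal M$, and hence $\mathcal M\le Cn^{-2}$ for small $c_0$. This completes \eqref{eq:step1}, and \eqref{eq:step2} follows from \eqref{eq:incr}, \eqref{eq:e1} and \eqref{eq:e2}.
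\end{proof}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:expansion}}]
\emph{The path.} Start from $\beta_0=\beta^0$. As long as $\cE_k$ holds and $\|\beta_k-\beta^0\|_\cX\le1/20$, let $\beta_{k+1}=\beta_k+d_{k+1}$, with $d_{k+1}$ given by Lemma~\ref{lem:step}. Let $k_*$ be the first $k\le n$ at which one of these two conditions fails, and let $k_*=n+1$ if there is none. Set $d_{k+1}=0$ for $k\ge k_*$. Then every increment satisfies \eqref{eq:step1}. Define $\Delta_k=\sum_{j\le k}d_j$, $\Delta=\Delta_n$ and $\cE=\{k_*>n\}$.

Fix $x\in\cX$. By \eqref{eq:step1}, $x^T\Delta_k$ is the sum of a martingale and a predictable term of modulus at most $Cp/n$. The increments of the martingale and the sum of its conditional variances are both at most $Cp/n$. For a real martingale started at zero, with increments bounded by $b$ and total conditional variance at most $V$, the maximum exceeds $t$ with probability at most $\exp\{-t^2/(2V+2bt)\}$ (Freedman, 1975). Apply this to both signs of the real and imaginary parts, and sum over $x\in\cX$. For small $c_0$,
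\[
\Pr\Big(\max_{k\le n}\|\Delta_k\|_\cX>1/20\Big)\le4n^6\exp\{-n/(Cp)\}\le n^{-2}.
\]
With Lemma~\ref{lem:event}, this gives $\Pr(\cE)\ge1-2n^{-2}$.

On $\cE$, the vector $\beta_n$ lies in $\cC$ and is a zero of $U(\nu_n,\cdot)=U_{\mathbf W}$. The measure $\rho_n+\sigma_n$ is carried by the sample, so Lemma~\ref{lem:monotone} applies on all of $\cC$. Hence this zero is unique, $\hTheta(\mathbf W)=J_n^{-1}$, and $\re J_n^{-1}$ is positive definite. The matrix $J_{\mathbf W}$ involves $a$ only at the sample covariates, so Lemma~\ref{lem:bounds}(ii) gives $\|J_{\mathbf W}\|\le C$ on $\cC$. By \eqref{eq:monotone}, the map \eqref{eq:iter} has squared Lipschitz constant at most $1-2h\kappa+Ch^2$, which is less than one for small $h$.

\emph{A conditional moment bound.} Let $\mathcal G$ be generated by $(Z_i,W_i)$, $i\in I$, where $I$ is a set of at most four indices. Put $D_k=\sup_t|S_{\nu_k,\beta^0}(t)-\mu_0(t)|$. We claim that
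\begin{equation}\label{eq:cond}
\max_{x\in\cX}\E(|x^T\Delta_k|^2\mid\mathcal G)\le Cp/n,\qquad\E(D_k^2\mid\mathcal G)\le C/n .
\end{equation}
For $j\notin I$, the pair $(Z_j,W_j)$ is independent of $\cF_{j-1}\vee\mathcal G$. So the conditional moment bounds for $d_j$ in \eqref{eq:step1} remain valid in this larger filtration. For $j\in I$, we use $|x^Td_j|\le Cp/n$. Orthogonality of martingale increments proves the first bound.

For the second bound, note that
\[
S_{\nu_k,\beta^0}(t)-\mu_0(t)=\frac1n\sum_{i\le k}\{W_i1(Y_i\ge t)e^{X_i^T\beta^0}-\mu_0(t)\}.
\]
The indices in $I$ contribute at most $C/n$. The other terms are independent and centered. After symmetrization and ordering by $Y_i$, their supremum is bounded by the largest partial sum of bounded terms with independent random signs, divided by $n$. Doob's $L^2$ inequality proves the claim.

\emph{Convergence of $J_k$ and $\psi_k$ in a fixed direction.} Let $v=\Theta c$, so that $\|v\|\le C$. On $\{k<k_*\}$, define
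\[
\mathcal R_k=\|(J_k-\Sigma)v\|^2+P|v^T(\psi_k-\psi_0)|^2,
\]
and set $\mathcal R_k=0$ elsewhere. We show that
\begin{equation}\label{eq:Rk}
\E\mathcal R_k\le Cp/n,\qquad0\le k\le n .
\end{equation}
We first replace $a_k$ by $a_0$, keeping $\nu_k$ fixed, and then replace $\nu_k$ by $P$.

On $\{k<k_*\}$,
\[
|a_k(x,t)-a_0(x,t)|\le C\Big\{|x^T\Delta_k|+\int|x_3^T\Delta_k|\,d\Gamma_k(z_3)+D_k\Big\}.
\]
Also $\Gamma_k\le C(P_n+P)$, where $P_n$ is the empirical measure. By Lemma~\ref{lem:bounds}(i), the first replacement contributes at most
\[
C\,\E\int\chi\,|v^T(x_1-x_2)|^2\big(|x_1^T\Delta_k|^2+|x_3^T\Delta_k|^2+D_k^2\big)\,d(P_n+P)^4(z_0,z_1,z_2,z_3).
\]
Write $P_n+P=n^{-1}\sum_i(\iota_{Z_i}+P)$ and expand the product measure. Each of the resulting measures involves at most four observations. Conditioning on these and using \eqref{eq:cond}, we bound the display by
\[
C(p/n)\,v^T\E\{G(P_n+P)\}v\le C(p/n)\{8\|G(P)\|+Cp/n\}\le Cp/n .
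\]

For the second replacement, write $\nu_k=n^{-1}\sum_im_i$, where $m_i=W_i\iota_{Z_i}$ for $i\le k$ and $m_i=P$ for $i>k$. These measures are independent and have mean $P$. Then
\[
J[\nu_k,a_0]v=\frac1{n^3}\sum_{i,j,l}\int H\,dm_i\,dm_j\,dm_l,\qquad H=\tfrac12\chi\,a_0(x_1,y_0)a_0(x_2,y_0)(x_1-x_2)^{\otimes2}v .
\]
Here $\|H\|\le Cp$ and $P^3\|H\|^2\le Cp\,v^TG(P)v\le Cp$. The $O(n^2)$ summands with a repeated index contribute at most $Cp/n$ in norm. Every other summand has mean $\Sigma v$ and second moment at most $Cp$. Two summands are independent unless they share an index, which happens for $O(n^5)$ pairs. Hence $\E\|J[\nu_k,a_0]v-\Sigma v\|^2\le Cp/n$.

For fixed $z$, the quantity $v^T\psi[\nu_k,a_0](z)$ is a sum of two statistics of the same kind, of orders one and two, with kernels bounded by $C\sqrt p$. The same count gives $\E|v^T\{\psi[\nu_k,a_0](z)-\psi_0(z)\}|^2\le Cp/n$. Integrating over $z$ completes the proof of \eqref{eq:Rk}.

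\emph{The expansion.} Put $\xi_{k+1}=nc^Td_{k+1}-W_{k+1}v^T\psi_0(Z_{k+1})$. Since $c=\Sigma v$ and $P\psi_0=0$, on $\{k<k_*\}$ we have
\begin{align*}
\xi_{k+1}&=nv^T(\Sigma-J_k)d_{k+1}+v^T\{nJ_kd_{k+1}-W_{k+1}\psi_k(Z_{k+1})+P\psi_k\}\\
&\quad+W_{k+1}v^T(\psi_k-\psi_0)(Z_{k+1})-v^TP(\psi_k-\psi_0).
\end{align*}
By \eqref{eq:step1} and \eqref{eq:step2}, $\E_k|\xi_{k+1}|^2\le C\{\mathcal R_k+(p/n)^2\}$ on this event. On its complement, which has probability at most $2n^{-2}$, we have $\E_k|\xi_{k+1}|^2\le C$. Thus $\E|\xi_{k+1}|^2\le Cp/n$ by \eqref{eq:Rk}. Moreover $|\E_k\xi_{k+1}|=n|c^T\E_kd_{k+1}|\le C\sqrt p/n$. Separating the martingale part from the drift gives
\[
\E\Big|\frac1{\sqrt n}\sum_{k=1}^n\xi_k\Big|^2\le\frac2n\sum_{k=1}^n\E|\xi_k|^2+2n\Big(\frac{C\sqrt p}n\Big)^2\le\frac{Cp}n,
\]
which is \eqref{eq:exp1}. Finally, on $\cE$,
\[
|c^T(J_n^{-1}-\Theta)c|^2=|v^T(\Sigma-J_n)J_n^{-1}c|^2\le\mathcal R_n/\kappa^2,
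\]
so \eqref{eq:exp2} follows from \eqref{eq:Rk}.
\end{proof}

\end{document}
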